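\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Ag}[1]{\langle#1\rangle}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}\newcommand{\fa}{\mathfrak a}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\bO}{{\partial\Omega}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Sharp spectral expansions in periodic homogenization]{Sharp expansions for
Dirichlet eigenvalues and eigenfunctions in periodic homogenization}
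\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the remainder in the first-order expansion of each Dirichlet eigenvalue
of a symmetric periodic elliptic system $-\dv(A(x/\e)\nabla)$. In a smooth strictly
convex domain it is $O(\e^2)$ for $d\ge3$ and $O(\e^{3/2})$ for $d=2$. We also find
the next term, which may oscillate for $d=2,3$ and is a constant times $\e^2$ for
$d\ge4$. In an arbitrary smooth domain, an explicit boundary integral gives the
first-order correction up to $O(\e^{2-\sigma})$ for every $\sigma>0$. In the strictly
convex case the eigenfunctions have $L^2$ remainder $O(\e^{3/2})$, with an extra
factor $|\log\e|^{1/2}$ in the plane. Examples show that these rates are optimal.
\end{abstract}
\maketitle

\section{Introduction}
We study the dependence on $\e$ of the Dirichlet spectrum of
\[
\cL_\e=-\dv(A(x/\e)\nabla)=-\partial_i\big(a_{ij}(x/\e)\partial_j\big)
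\]
in a bounded $C^\infty$ domain $\Omega\subset\R^d$, $d\ge2$. The $a_{ij}$ are real
$m\times m$ matrices, and repeated indices are summed. The following hypotheses are in
force throughout.
\begin{itemize}
\item Ellipticity: $\Lambda^{-1}|\xi|^2\le a_{ij}\xi_j\cdot\xi_i\le\Lambda|\xi|^2$ for all
$\xi_1,\dots,\xi_d\in\R^m$.
\item Periodicity and regularity: $a_{ij}\in C^\infty(\T^d)$, where $\T^d=\R^d/\Z^d$.
\item Symmetry: $a_{ij}^T=a_{ji}$.
\end{itemize}
We call $\Omega$ strictly convex if all principal curvatures of $\bO$ are positive. Let
$\cL_0=-\dv(\widehat A\nabla)$ be the homogenized operator, and list the eigenvalues
$\lambda_{\e,k}$ of $\cL_\e$, $\e\ge0$, in increasing order. Fix an eigenvalue
$\lambda_0=\lambda_{0,L}=\dots=\lambda_{0,L+M-1}$ of multiplicity $M$, with eigenspace $\cE$.
Let $S_\e$ be the spectral projection for $\lambda_{\e,L},\dots,\lambda_{\e,L+M-1}$.

Santosa and Vogelius \cite{SV} and Moskow and Vogelius \cite{MV} found that
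$(\lambda_{\e,k}-\lambda_{0,k})/\e$ need not converge in a polygon with rational normals.
For strictly convex domains, G\'erard-Varet and Masmoudi \cite{GM12} homogenized the
underlying boundary layer problem, and Prange \cite{Pr1} deduced a first-order expansion
in the plane. Using the boundary layer estimates of \cite{AKMP,SZ18,SZ20}, Zhuge \cite{Zh}
proved that in strictly convex domains, for some constant $\theta$ and every $\sigma>0$,
\begin{equation}\label{old}
\Big|\frac1M\sum_{j=0}^{M-1}\lambda_{\e,L+j}-\lambda_0-\e\theta\Big|\le C_\sigma
\begin{cases}\e^{3/2-\sigma},&d\ge3,\\ \e^{5/4-\sigma},&d=2.\end{cases}
\end{equation}
He also expanded $S_\e$ with error $O(\e^{3/2-\sigma})$ for $d\ge3$, and suggested that the
exponent $3/2$ in \eqref{old} is optimal. To our knowledge these are the best bounds so far.
We show that the true exponents are $2$ and $3/2$, for each eigenvalue separately.

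To state the results, let $\chi$ and $\varUpsilon$ be the first- and second-order
correctors (see Section~\ref{s2}). For a unit vector $n$ put $\chi_n=n_j\chi_j$ and
$D=\nabla_y+n\,\partial_t$. For smooth $f$ on $\T^d$, let $V=V_nf$ be the bounded solution of
the lifted half-space problem of \cite{GM11,GM12},
\begin{equation}\label{half}
D\cdot(A(y)DV)=0\ \text{ in }\T^d\times(0,\infty),\qquad V(\cdot,0)=f,
\end{equation}
and let $\cN_nf=n\cdot ADV|_{t=0}$. Define the $m\times m$ matrices
\[
\omega(n,y)=n_ia_{ij}(n_j+\partial_j\chi_n)-\cN_n\chi_n,\qquad E(n,y)=\omega^T\chi_n .
\]
We write $[F]_k$ for the $k$th Fourier coefficient of $F$ in $y$, and $[F]=[F]_0$. On $\bO$,
$n=n(x)$ is the \emph{inward} unit normal. With
$\cC=[a_{il}\partial_l\varUpsilon_{jk}+a_{ij}\chi_k]\,\partial_i\partial_j\partial_k$,
consider the quadratic form
\[
q_\e(\phi)=\int_\bO E(n,x/\e)\,\partial_n\phi\cdot\partial_n\phi\,dS
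-\int_\Omega\cC\phi\cdot\phi\,dx,\qquad\phi\in\cE .
\]
Let $q_0$ be the same form with $[E]$ in place of $E$. The eigenvalues of a form $q$ on
$\cE$, relative to the $L^2$ norm, are denoted by $\theta_0(q)\le\dots\le\theta_{M-1}(q)$.
If $\Omega$ is strictly convex, with Gauss curvature $\mathcal K$, let $x_k^+$ and $x_k^-$
be the maximum and minimum points of $k\cdot x$ on $\bO$, and put
\[
p_s(\phi)=\sum_{k\in\Z^d\setminus\{0\}}\sum_\pm
\frac{e^{2\pi is\,k\cdot x_k^\pm\mp i\pi(d-1)/4}}{|k|^{(d-1)/2}\,\mathcal K(x_k^\pm)^{1/2}}
\,\big([E]_k\,\partial_n\phi\cdot\partial_n\phi\big)(x_k^\pm).
\]
This form is real, and almost periodic in $s$. Finally, set
\[
(\alpha_\e,\beta_\e)=(\e,\ \e^{1/2})\ \text{ if }d\ge3,\qquad
(\alpha_\e,\beta_\e)=(\e^{1/2},\ \e^{1/2}|\log\e|^{1/2})\ \text{ if }d=2 .
\]

\begin{theorem}\label{T1}
Let $\Omega$ be strictly convex and $0\le j<M$. For small $\e$,
\begin{equation}\label{main}
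|\lambda_{\e,L+j}-\lambda_0-\e\,\theta_j(q_0)|\le C\e\alpha_\e .
\end{equation}
More precisely, for $d\ge3$ there is a form $q_1$, independent of $\e$, such that
\[
\lambda_{\e,L+j}=\lambda_0+\theta_j\big(\e q_0+\e^{(d+1)/2}p_{1/\e}+\e^2q_1\big)+o(\e^2).
\]
In particular, for $d\ge4$ we have
$\lambda_{\e,L+j}=\lambda_0+\e\theta_j(q_0)+\e^2\theta_j'+o(\e^2)$ with a constant
$\theta_j'$. For $d=2$,
\[
\lambda_{\e,L+j}=\lambda_0+\theta_j\big(\e q_0+\e^{3/2}p_{1/\e}\big)+O(\e^2|\log\e|).
\]
\end{theorem}

No geometric hypothesis is needed if the oscillating integral is kept. A unit vector is
\emph{rational} if it is a multiple of an integer vector. We sometimes assume
\begin{equation}\label{I}
n(x)\text{ is irrational for a.e. }x\in\bO .
\end{equation}
This holds for all strictly convex domains and for all real-analytic boundaries.

\begin{theorem}\label{T2}
For every bounded smooth $\Omega$, every $\sigma>0$ and $0\le j<M$,
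\begin{equation}\label{general}
|\lambda_{\e,L+j}-\lambda_0-\e\,\theta_j(q_\e)|\le C_\sigma\e^{2-\sigma}.
\end{equation}
Under \eqref{I}, $\lambda_{\e,L+j}=\lambda_0+\e\theta_j(q_0)+o(\e)$. This last error is
$O(\e^{1+1/p})$ if $\bO$ has type at most $p$, in the sense that the restriction to $\bO$ of
each nonzero linear function has at each point a nonzero derivative of some order between
$1$ and $p$.
\end{theorem}

We turn to eigenfunctions. For $f\in C^\infty(\bO\times\T^d;\R^m)$ let $v_\e(f)$ solve
\[
\cL_\e v=0\ \text{ in }\Omega,\qquad v=f(x,x/\e)\ \text{ on }\bO .
\]
Let $v_0(f)$ be the solution of $\cL_0v=0$ with boundary values
$f^*=(n_in_j\hat a_{ij})^{-1}[\omega^Tf]$. These are the homogenized data of \cite{AKMP}.
Let $T_\e$, $\e\ge0$, be the inverse of $\cL_\e$ with zero Dirichlet condition. Following
\cite{Zh}, put
\[
K^{bl}\phi=T_0\cC\phi-v_0(\chi\nabla\phi),\qquad
\cG=(\lambda_0^{-1}-T_0)^{-1}(I-S_0),\qquad \Psi^{bl}=\lambda_0^{-1}\cG K^{bl}.
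\]
Green's formula gives $q_0(\phi)=-\lambda_0\Ag{K^{bl}\phi,\phi}$, where $\Ag{\cdot,\cdot}$ is the
$L^2(\Omega)$ inner product. So the constant $\theta$ in \eqref{old} is the mean of the
$\theta_j(q_0)$. We write $F^\e(x)=F(x,x/\e)$.

\begin{theorem}\label{T3}
Let $\Omega$ be strictly convex and $\Pi_\e=(\chi^\e\nabla+\Psi^{bl})S_0$. Then
\begin{equation}\label{proj}
\norm{S_\e-S_0-\e(\Pi_\e+\Pi_\e^*)}_{L^2(\Omega)\to L^2(\Omega)}\le C\e\beta_\e .
\end{equation}
If $\lambda_0$ is simple, let $\phi_\e,\phi_0$ be normalized eigenfunctions with
$\Ag{\phi_\e,\phi_0}>0$, and let $\psi=\Psi^{bl}\phi_0$. Then
\begin{equation}\label{efun}
\norm{\phi_\e-\phi_0-\e(\chi^\e\nabla\phi_0+\psi)}_{L^2(\Omega)}\le C\e\beta_\e .
\end{equation}
In $L^2(\Omega')$, for $\Omega'\Subset\Omega$, the error in \eqref{efun} is $O(\e\alpha_\e)$, and
\[
\nabla\phi_\e=(I+\nabla\chi)^\e\nabla\phi_0+\e\big\{(\chi I+\nabla\varUpsilon)^\e\nabla^2\phi_0
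+(I+\nabla\chi)^\e\nabla\psi\big\}+O(\e\alpha_\e).
\]
If $\Omega$ only satisfies \eqref{I}, the left sides of \eqref{proj} and \eqref{efun} are $o(\e)$.
\end{theorem}

Theorem \ref{T3} rests on the following result for the boundary layer problem.

\begin{theorem}\label{T4}
For every bounded smooth $\Omega$, $f^*$ is Lipschitz on $\bO$. Under \eqref{I},
$v_\e(f)\to v_0(f)$ in $L^2(\Omega)$. If $\Omega$ is strictly convex, then
\[
\norm{v_\e(f)-v_0(f)}_{L^2(\Omega)}\le C\beta_\e,\qquad
|\Ag{v_\e(f)-v_0(f),F}|\le C_F\,\alpha_\e\quad\text{for }F\in C^\infty(\overline\Omega).
\]
\end{theorem}

It was known that $f^*\in W^{1,p}$ for all $p<\infty$ \cite{SZ20}; see also \cite{FZ}. The known
$L^2$ rates were $\e^{1/2-\sigma}$ for $d\ge3$ and $\e^{1/4-\sigma}$ for $d=2$ \cite{AKMP,SZ18}.
In particular the planar exponent $1/4$, which had been regarded as sharp, is not.
Domains of finite type were treated in \cite{Zh18}, and an extension to boundaries without
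rational flat pieces was anticipated in \cite{GM12}.

\begin{theorem}\label{T5}
Take $m=1$ and the first eigenvalue.
\begin{enumerate}
\item[(a)] For each $d\ge2$ there are $A$ and a ball for which the left side of \eqref{main}
is not $o(\e\alpha_\e)$. For $d=3$ it can happen that
$\e^{-2}(\lambda_{\e,1}-\lambda_0-\e\theta_0(q_0))$ has no limit.
\item[(b)] For each $d\ge2$ there are $A$ and a ball for which the left side of \eqref{efun}
is at least $c\e\beta_\e$, and $\norm{v_\e(f)-v_0(f)}_{L^2}\ge c\beta_\e$ for $f=\chi\nabla\phi_0$.
\item[(c)] There are $A$ and a smooth planar domain for which \eqref{general} fails with $\sigma=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not treat the Neumann problem or track the dependence on $\lambda_0$. We also do not
decide whether the logarithm in the last formula of Theorem \ref{T1} is necessary.
\end{remark}

The paper is organized as follows. Section \ref{s2} collects known estimates and two lemmas
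on oscillatory integrals. In Section \ref{s3} we show that $DV_nf$ is integrable in $t$
uniformly in $n$, with no Diophantine condition, and deduce that $V_nf$ is Lipschitz in $n$.
This allows us, in Section \ref{s4}, to assemble the half-space solutions into a single
approximation of $v_\e(f)$. The error in the energy is quadratic in the residual of this
approximation, and that is the source of the gain over \eqref{old}. Sections
\ref{s5}--\ref{s8} prove Theorem \ref{T4}, Theorems \ref{T1} and \ref{T2}, Theorem \ref{T3},
and Theorem \ref{T5}, in this order. The reduction of the spectral problem to the boundary
layer problem follows \cite{Os,MV,Zh}. Stationary phase was applied to oscillating Dirichlet
data in \cite{ASS}. The form \eqref{half}, with coefficients independent of $t$, is also used
in \cite{Mo} to compute $\cN_n$.

\section{Notations and Preliminaries}\label{s2}
Throughout, $\e$ is small. Constants may depend on $A$, $\Omega$, $\lambda_0$ and finitely many
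derivatives of the data, but not on $\e$, $n$ or $t$. We write $\delta$ for the distance to
the boundary and $\fa(u,v)=\int_\Omega A^\e\nabla u\cdot\nabla v$. For $k\ne0$,
$\varrho_k=|k-(k\cdot n)n|/|k|$ is the sine of the angle between $k$ and $n$. The correctors
are the periodic matrices of mean zero with
\[
\cL_1\chi_j=\partial_ia_{ij},\qquad
\cL_1\varUpsilon_{jk}=a_{jk}+a_{jl}\partial_l\chi_k+\partial_l(a_{lj}\chi_k)-\hat a_{jk},\qquad
\hat a_{jk}=[a_{jk}+a_{jl}\partial_l\chi_k].
\]
We use five known facts.

\smallskip\noindent{\bf(P1)} \cite{AL} Let $\mathcal O$ be $\Omega$ or a half-space. If
$\cL_\e u=h$ in $\mathcal O\cap B_{2r}$ and $u=g$ on $\partial\mathcal O\cap B_{2r}$, then
\[
\norm{\nabla u}_{L^\infty(\mathcal O\cap B_r)}\le C\big(r^{-1}\norm u_\infty+r\norm h_\infty
+\norm{\nabla_{\tan}g}_\infty+r\norm{\nabla^2_{\tan}g}_\infty\big),
\]
with norms on the right taken in $B_{2r}$. For solutions in all of $\Omega$,
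$\norm u_\infty\le C(\norm g_\infty+\norm h_\infty)$. In particular $|v_\e(f)|+\e|\nabla v_\e(f)|\le C$.

\smallskip\noindent{\bf(P2)} \cite[\S2]{GM12}, \cite[\S3]{Pr2}, \cite[\S2]{SZ20} Uniformly over all
half-spaces, the Green function and Poisson kernel of $\cL_1$ satisfy, with $r=|x-x'|$,
\[
|\mathsf G(x,x')|\le\frac{C\delta(x)\delta(x')}{r^d},\quad|\nabla_x\mathsf G|\le\frac C{r^{d-1}},\quad
|\mathsf P(x,x')|\le\frac{C\delta(x)}{r^d},\quad|\nabla_x\mathsf P|\le\frac C{r^d}.
\]
A solution with $|u|\le C(1+\delta)^{1/2}$ and continuous boundary values is their Poisson
integral. The first two bounds give $|\mathsf G|\le C\delta(x)^{1/2}r^{3/2-d}$ for
$r\le\delta(x)/2$, and hence
\begin{equation}\label{green}
\int_{\{\delta(x')=s\}}|\mathsf G(x,x')|\,dS(x')\le C\min(\delta(x),s).
\end{equation}

\noindent{\bf(P3)} \cite[Proposition 2]{GM11}, \cite[\S2]{SZ20} For every unit vector $n$,
\eqref{half} has a smooth solution such that $DV$ and all its derivatives are in
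$L^2(\T^d\times\R_+)$. Each of these norms is bounded by a $C^N$ norm of $f$, uniformly in $n$.
(The references use $y-tn$ as the torus variable.)

\smallskip\noindent{\bf(P4)} \cite[Theorem 2.4]{KLS} For $F\in L^2(\Omega)$,
\[
\norm{T_\e F-T_0F-\e(\chi_j^\e-v_\e(\chi_j))\partial_jT_0F}_{H^1(\Omega)}\le C\e\norm F_{L^2(\Omega)}.
\]
In particular $\norm{T_\e-T_0}_{L^2\to L^2}\le C\e$.

\smallskip\noindent{\bf(P5)} \cite[Chapter 1]{BLP} For $F\in C^\infty(\overline\Omega)$ the two-scale
construction gives $u_j\in C^\infty(\overline\Omega\times\T^d)$ with $u_0=T_0F$,
$u_1=\chi\nabla u_0+T_0\cC u_0$, and $\cL_\e\sum_{j\le4}\e^ju_j^\e=F+O(\e^3)$ uniformly. By (P1),
\begin{equation}\label{two}
T_\e F=u_0+\sum_{j=1}^2\e^j\big(u_j^\e-v_\e(u_j)\big)+\rho_\e,\qquad
|\rho_\e|+\e|\nabla\rho_\e|\le C\e^3 .
\end{equation}

\begin{lemma}\label{equi}
Under \eqref{I}, $\int_\bO F^\e\,dS\to\int_\bO[F]\,dS$ for every $F\in L^1(\bO;C(\T^d))$.
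\end{lemma}
\begin{proof}
By density take $F=c(x)e^{2\pi ik\cdot y}$ with $k\ne0$. The tangential gradient of $k\cdot x$ is
nonzero a.e. By the coarea formula, the image of $c\,dS$ under $k\cdot x$ is absolutely
continuous. Apply the Riemann--Lebesgue lemma.
\end{proof}

\begin{lemma}\label{osc}
Let $\Omega$ be strictly convex, let $c$ have Lipschitz norm at most $1$ on $\bO$, and let
$|\xi|\ge2$.

{\rm(a)} We have
\[
\int_\bO c\,e^{2\pi i\xi\cdot x}dS=|\xi|^{-\frac{d-1}2}\sum_\pm(c\mathcal K^{-1/2})(x_\xi^\pm)\,
e^{2\pi i\xi\cdot x_\xi^\pm\mp i\pi(d-1)/4}+r(\xi).
\]
For $d=2$, $|r|\le C|\xi|^{-1}\log|\xi|$. For $d\ge3$, $|r|\le C|\xi|^{-1}$, and $|\xi|r\to0$ along
each ray.

{\rm(b)} For $w\in H^1(\Omega)$,
$\big|\int_\bO c\,w\,e^{2\pi i\xi\cdot x}dS\big|\le C\beta_{1/|\xi|}\norm w_{H^1(\Omega)}$.
\end{lemma}
\begin{proof}
(a) Let $e_T$ be the tangential part of $\xi/|\xi|$. Then $\varrho=|e_T|$ is comparable to the
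distance to $\{x_\xi^+,x_\xi^-\}$. For smooth $c$, stationary phase \cite[Chapter VIII]{St} gives
$r=O(|\xi|^{-(d+1)/2})$. So we may subtract a smooth function and assume $|c|\le C\varrho$. The
field $ce_T/\varrho^2$ is then bounded, and its surface divergence is $O(1/\varrho)$. For $d\ge3$
this divergence is integrable, and the integral equals
\[
-(2\pi i|\xi|)^{-1}\int_\bO\dv_{\bO}(ce_T/\varrho^2)\,e^{2\pi i\xi\cdot x}dS .
\]
The last integral is bounded, and tends to zero along rays as in Lemma \ref{equi}. For $d=2$,
integrate by parts only where $\varrho>|\xi|^{-1/2}$. The remaining arcs and the endpoints
contribute $O(1/|\xi|)$.

(b) Mollifying $c$ at scale $|\xi|^{-1/2}$ changes it by $O(|\xi|^{-1/2})$. So we may assume
$|\nabla^jc|\le C_j|\xi|^{j/2}$ for all $j$. Then
\[
\Big|\int_\bO c\,e^{2\pi i\xi'\cdot x}dS\Big|\le C|\xi|^{-(d-1)/2}\qquad\text{for }|\xi'-\xi|\le|\xi|/2 .
\]
Indeed, with $\varrho$ defined by $\xi'$, the set $\varrho\le|\xi|^{-1/2}$ has area of this size,
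and on $\varrho\approx2^j|\xi|^{-1/2}$ each integration by parts gains a factor $2^{-j}$. Extend $w$
to $H^1(\R^d)$ and split it as $w'+w''$ at frequency $|\xi|/2$. The high part satisfies
$\norm{w''}_{L^2(\bO)}^2\le C\norm{w''}_{L^2}\norm{w''}_{H^1}\le C|\xi|^{-1}\norm w_{H^1}^2$. By Fourier
inversion, the low part contributes at most
\[
C|\xi|^{-\frac{d-1}2}\Big(\int_{|\eta|\le|\xi|}\frac{d\eta}{1+|\eta|^2}\Big)^{1/2}\norm w_{H^1}
\le C\beta_{1/|\xi|}\norm w_{H^1}.\qedhere
\]
\end{proof}

\section{The Half-Space Problem}\label{s3}
For $s\in\R$, call $u(x)=V(x,x\cdot n-s)$, defined for $x\cdot n>s$, a \emph{slice} of $V$. On a
slice, $\nabla u=DV$, $\delta=t$, and \eqref{half} becomes $\cL_1u=0$. Every point $(y,t)$ lies on a
slice. By (P2), \eqref{half} has at most one bounded solution. With sums over
$k\in\Z^d\setminus\{0\}$, define
\[
b(t)=\sum\frac{|k|^{-d-1}}{1+\varrho_kt},\qquad
\gamma(t)=\sum\frac{|k|^{-d-1}\varrho_k^{1/2}}{(1+t)^{1/2}(1+\varrho_kt)^{3/2}},\qquad
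\Gamma(t)=1+\int_0^tb .
\]
The functions $b,\gamma$ are continuous in $n$, nonincreasing in $t$, and comparable to $1$ on
$[0,2]$. They change by a bounded factor when $t$ is doubled. Termwise computation gives
\begin{equation}\label{env}
(1+t)\gamma(t)+\int_t^\infty\gamma\le Cb(t),\qquad
(1+t)b(t)+\int_0^\infty\min(t,s)\gamma(s)\,ds\le C\Gamma(t)\le C(1+t).
\end{equation}
In particular $\int_0^\infty\gamma\le C$ for all $n$. If $n$ is irrational, $b(t)\to0$ as $t\to\infty$.

\begin{lemma}\label{decay}
Let $V=V_nf$ and $f^*=(n_in_j\hat a_{ij})^{-1}[\omega^Tf]$. Then $DV$ and each of its derivatives
are $O(\gamma(t))$, while $V-f^*$ and each of its derivatives are $O(b(t))$. Moreover
$[\cN_nf]_k=0$ if $k\in\Z^d\cap\R n$.
\end{lemma}
\begin{proof}
Take $V$ from (P3). By Sobolev embedding, $DV$ and its derivatives are bounded. Since $n\cdot D$
differentiates along the lines $t\mapsto(y+tn,t)$, every derivative of $V$ is $O(1+t^{1/2})$. As
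$A$ does not depend on $t$, each $Z=\partial_t^jV$ solves the same equation. So (P2) on slices
gives $|Z|\le C$ and $|DZ|\le C/(1+t)$. Interior Schauder estimates on unit balls give
\begin{equation}\label{schauder}
|D^\nu Z(y,t)|\le C_\nu\sup_{|s-t|\le1}\norm{DZ(\cdot,s)}_\infty\qquad(|\nu|\ge1,\ t\ge2).
\end{equation}
Because $\nabla_y=D-n\partial_t$, all derivatives of $V$ are bounded and all derivatives of $DV$
are $O(1/(1+t))$. The part of $[DV]_k$ orthogonal to $n$ is $2\pi i(k-(k\cdot n)n)[V]_k$. Hence
\begin{equation}\label{four}
|[V]_k(t)|\le C_N|k|^{-N}(1+\varrho_kt)^{-1}\qquad\text{for all $N$ and }k\ne0 .
\end{equation}

Now let $t\ge1$. On a slice, write $V$ at depth $2t$ as the Poisson integral of its values at
depth $t$. Constants are solutions, so before differentiating we may subtract the value at the
nearest point of depth $t$. Two points of that hyperplane at distance $r$ have values of
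$e^{2\pi ik\cdot x}$ differing by at most $C\min(1,|k|\varrho_kr)^{1/2}$. By (P2) and \eqref{four},
\[
|DV(y,2t)|\le C\sum_{k\ne0}|[V]_k(t)|\int_{\R^{d-1}}\frac{\min(1,|k|\varrho_k|x'|)^{1/2}}{(t+|x'|)^d}dx'
\le C\sum_{k\ne0}\frac{\min(1,\varrho_kt)^{1/2}}{|k|^{d+1}\,t\,(1+\varrho_kt)}\le C\gamma(t).
\]
Applying this to each $\partial_t^jV$ and using \eqref{schauder} proves the first assertion. Since
$\partial_t[V]=[n\cdot DV]$, the mean $[V](t)$ has a limit $V_\infty$, and differs from it by
$O(b(t))$. Together with \eqref{four} and $\partial_t=n\cdot D-n\cdot\nabla_y$, this proves the second
assertion with $V_\infty$ in place of $f^*$.

The equation gives $2\pi ik\cdot[ADV]_k+\partial_t[n\cdot ADV]_k=0$. For $k\in\R n$ it follows that
$|[n\cdot ADV]_k|$ is constant in $t$, hence zero. This is the last assertion.

To identify $V_\infty$, let $U=tI+\chi_n-V_n\chi_n$. It solves the equation, and at $t=0$ we have
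$U=0$ and $n\cdot ADU=\omega$. By symmetry of $A$, the quantity
\[
\big[(n\cdot ADU)^TV-U^T(n\cdot ADV)\big]
\]
is independent of $t$. At $t=0$ it equals $[\omega^Tf]$. As $t\to\infty$ the second term tends to
zero, because $U=tI+O(1)$, $[n\cdot ADV]=0$ and $DV\to0$. Also
$n\cdot ADU\to n\cdot A(n+\nabla\chi_n)$. This matrix has mean $n_in_j\hat a_{ij}$. Its coefficients
with $0\ne k\in\R n$ vanish, since $A(n+\nabla\chi_n)$ is divergence free. For $k\notin\R n$ we have
$[V]_k\to0$ by \eqref{four}. Thus $[\omega^Tf]=n_in_j\hat a_{ij}V_\infty$.
\end{proof}

\begin{lemma}\label{lip}
Let $n,n'$ be unit vectors, $\eta=n'-n$ and $D'=D+\eta\partial_t$.

{\rm(a)} For all $N$ and $\ell$, $\norm{V_{n'}f-V_nf}_{C^N(\T^d\times[0,\ell])}\le C_{N,\ell}|\eta|$.

{\rm(b)} If $n$ is irrational, then at every $(y,t)$, with $\Gamma$ defined by $n$,
\[
\limsup_{n'\to n}|\eta|^{-1}\big(|V_{n'}f-V_nf|+(1+t)|D'V_{n'}f-DV_nf|\big)\le C\Gamma(t).
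\]
\end{lemma}
\begin{proof}
At first allow different data: $V=V_nf$ and $V'=V_{n'}f'$. Put $Z=\partial_tV$ and
$\chi_\eta=\eta_j\chi_j$. Since $A(\eta+\nabla\chi_\eta)$ is divergence free,
\[
D'\cdot AD'(V+\chi_\eta Z)=\eta\cdot ADZ+\big(A(\eta+\nabla\chi_\eta)\big)\cdot D'Z+D'\cdot(A\chi_\eta D'Z).
\]
By Lemma \ref{decay}, $Y=V'-V-\chi_\eta Z$ is bounded and
\[
|D'\cdot AD'Y|\le h(t):=C|\eta|\big(\gamma(t)+|\eta|b(t)\big).
\]
Let $\nu\ge2$ and $t_0=\nu/|\eta|$. On a slice for $n'$, subtract from $Y$ the Poisson integral of
its boundary values and the Green potential of the source restricted to depth less than
$2t_0$. By \eqref{green}, this potential is at most $C\int_0^{2t_0}\min(t,s)h(s)\,ds$. What remains
solves the homogeneous equation up to depth $2t_0$ and vanishes on the boundary. By (P1), for
$t\le t_0$ it is at most $(Ct/t_0)\big(1+\int_0^{2t_0}s\,h(s)\,ds\big)$. Since
$ts/t_0\le2\min(t,s)$ here, \eqref{env} gives
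\begin{equation}\label{Y}
|Y|\le C\norm{f'-f}_\infty+C|\eta|\big\{\Gamma(t)+t|\eta|\,\Gamma(2\nu/|\eta|)+t/\nu\big\}
\qquad(t\le t_0).
\end{equation}
Taking $\nu=2$, and using boundedness for $t>t_0$, we obtain
\begin{equation}\label{sup}
|V'-V|\le C\norm{f'-f}_\infty+C|\eta|(1+t).
\end{equation}

From now on $f'=f$. For (a), put $W=V'-V$. All derivatives of $D'\cdot AD'W$ are $O(|\eta|)$. We show
by induction on $j$ that $\partial_t^jW$ and all its $D'$-derivatives are $O(|\eta|)$ on bounded
ranges of $t$. At $t=0$ we have
\[
0=(n'\cdot\nabla_y)^jW=(n'\cdot D'-\partial_t)^jW .
\]
So $\partial_t^jW|_{t=0}$ is a combination of $D'$-derivatives of $\partial_t^lW$ with $l<j$ (it is
zero for $j=0$). Thus it is $O(|\eta|)$, together with all its derivatives in directions
orthogonal to $n'$. Now \eqref{sup}, applied to the solutions $\partial_t^jV'$ and $\partial_t^jV$,
bounds $\partial_t^jW$. Schauder estimates on slices, up to the boundary, complete the induction.
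Since $\nabla_y=D'-n'\partial_t$, (a) follows.

For (b), note that $b(t)\to0$, so $|\eta|\Gamma(2\nu/|\eta|)\to0$ as $\eta\to0$. Letting $\eta\to0$ and
then $\nu\to\infty$ in \eqref{Y} gives
\[
\limsup_{\eta\to0}|\eta|^{-1}\sup_{s\le2t}\norm{Y(\cdot,s)}_\infty\le C\Gamma(t).
\]
For $t\ge1$, (P1) gives $t|D'Y|\le C\sup_{s\le2t}\norm{Y(\cdot,s)}_\infty+Ct^2h(t/2)$, and
$t^2\gamma(t)\le C\Gamma(t)$. Finally,
$D'V'-DV=D'Y+\eta Z+D'(\chi_\eta Z)=D'Y+O(|\eta|b)$. For $t\le1$ use (a).
\end{proof}

By (a), $\cN_nf$, $\omega$ and $E$ are Lipschitz in $n$ with values in every $C^N(\T^d)$. So their
Fourier coefficients have Lipschitz norms $O(|k|^{-N})$ for all $N$. It also follows that $f^*$ is
Lipschitz, which is the first assertion of Theorem \ref{T4}.

\section{Energy of the Boundary Layer}\label{s4}
For $f\in C^\infty(\bO\times\T^d;\R^m)$ write $V(x,\cdot,\cdot)=V_{n(x)}f(x,\cdot)$ and
$\cN f(x,\cdot)=\cN_{n(x)}f(x,\cdot)$. The quantities $\varrho_k,b,\gamma,\Gamma$ are evaluated at
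$n(x)$. The aim of this section is to estimate
\[
\cR_\e(f,g)=\fa(v_\e(f),v_\e(g))+\frac1\e\int_\bO(\cN f\cdot g)^\e\,dS .
\]

\begin{proposition}\label{energy}
For every smooth $\Omega$ and $\sigma>0$, $|\cR_\e(f,g)|\le C_\sigma\e^{-\sigma}$. If $\Omega$ is
strictly convex, then $\cR_\e(f,g)=O(|\log\e|)$ for $d=2$, and $\cR_\e(f,g)$ has a finite limit for
$d\ge3$.
\end{proposition}

We cut off the half-space solutions at a distance $R(x)$ from the boundary. Given $R>0$ on
$\bO$, put
\[
t_*=\frac R\e,\qquad\kappa=\frac\e{R^2},\qquad
\tau=\sum_{k\ne0}\frac{\min(t_*,1/\varrho_k)}{|k|^{d+1}},\qquad J=1+\int_\bO\kappa\tau\,dS .
\]
If $\Omega$ is strictly convex we take $R=\e^{1/2}$, so that $\kappa=1$. The Gauss map is then a
diffeomorphism, and therefore
\begin{equation}\label{J}
J\le C\quad(d\ge3),\qquad J\le C|\log\e|\quad(d=2).
\end{equation}
In general we adapt $R$ to the curvature, in the spirit of the stopping-time scales of \cite{Fe}.

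\begin{lemma}\label{scale}
For each integer $N\ge2$ there is $R:\bO\to[c\e^{1/2},\e^{1/N}]$, $1$-Lipschitz for the geodesic
distance, such that $|\nabla n|\le\kappa$ and $J\le C_N\e^{-1/N}|\log\e|$.
\end{lemma}
\begin{proof}
Work on one component of $\bO$, with geodesic balls $\Delta(x,r)$. Put $w=|\nabla n|+\e^{1-2/N}$ and
\[
R(x)=\min_{x'}\big\{\operatorname{dist}(x,x')+(\e/w(x'))^{1/2}\big\}.
\]
Then $R$ is $1$-Lipschitz, has the stated range, and $w\le\kappa$. A minimizing $x'$ lies in
$\Delta(x,R(x))$ and has $w(x')\ge\kappa(x)$. On this ball, in local coordinates, $\nabla n$ is within
$O(R^N)=O(\e)$ of a polynomial of degree less than $N$. All norms on such polynomials are
equivalent, and $w\ge\e$. Hence
\[
\kappa(x)\le\sup_{\Delta(x,R(x))}w\le CR(x)^{1-d}\int_{\Delta(x,R(x)/2)}w\,dS .
\]
Fix $k$ and put $\mu=(\varrho_k+\e/R)^{-1}$. On $\Delta(x,R(x)/2)$ we have $R\approx R(x)$ and
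$|\nabla n|\le4\kappa(x)$. So there $\varrho_k$ varies by $O(\e/R(x))$, and $\mu(x)\le C\mu$. By Fubini's
theorem,
\[
\int_\bO\kappa\min(t_*,1/\varrho_k)\le2\int_\bO\kappa\mu\le C\int_\bO w\mu
\le C\e^{-1/N}+C\int_\bO\frac{|\nabla n|}{\varrho_k+\e}.
\]
Let $e=k/|k|$ and $e_T=e-(e\cdot n)n$. Where $\varrho_k=|e_T|\le1/2$ we have
$|\nabla n|\le2|\nabla e_T|$. It therefore suffices to bound $\int|u'|/(|u|+\e)$, where $u$ is a
component of $e_T$ restricted to a coordinate line. These functions are smooth uniformly in
$k$. Cut the line into intervals of length $\e^{1/N}$. On each of them, $u$ is within $O(\e)$ in
$C^1$ of a polynomial $P$ of degree at most $N$. Since $|P|$ has at most $2N$ intervals of
monotonicity, $\int|P'|/(|P|+\e)\le C_N|\log\e|$. Summing over the intervals, and then over $k$,
proves the lemma.
\end{proof}

With either choice of $R$ we have $|\nabla n|\le C\kappa\le C$. The Cauchy--Schwarz inequality gives
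$\int_0^{t_*}b^2\le C\tau$. Using it again, together with Hardy's inequality, and integrating
$b$ termwise for the last bound, we get
\begin{equation}\label{tau}
\frac{\Gamma(t_*)^2}{t_*}\le C\tau,\qquad\int_0^{t_*}\frac{b\,\Gamma}{1+t}\,dt\le C\tau,\qquad
\Gamma(t_*)\le C\tau|\log\e| .
\end{equation}

By Lemma \ref{lip}(a), $x\mapsto V(x,\cdot,\cdot)$ is Lipschitz, hence a.e.\ differentiable, with
values in each $H^N(\T^d\times(0,\ell))$. For a.e.\ $x$, either $n(x)$ is irrational or
$\nabla n(x)=0$, because there are only countably many rational directions. Lemmas \ref{decay}
and \ref{lip} thus give, for a.e.\ $x$,
\begin{equation}\label{slow}
|\nabla_x(V-f^*)|\le C(1+\kappa\Gamma),\qquad|\nabla_xDV|\le C\Big(\gamma+\frac{\kappa\Gamma}{1+t}\Big).
\end{equation}

Let $\pi$ be the nearest-point projection onto $\bO$, so that $\nabla\delta=n\circ\pi$ near $\bO$. For
a function $\Phi(x,y,t)$ write $\Phi^\e(x)=\Phi(\pi x,x/\e,\delta/\e)$. Then $\nabla\Phi^\e$ equals
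$\e^{-1}(D\Phi)^\e$ plus the derivative in the first variable. Fix a smooth $\zeta_0$ equal to $1$ on
$[0,1/2]$ and to $0$ on $[1,\infty)$, and put $\zeta=\zeta_0(\delta/R\circ\pi)$. Define
\[
z_f=\zeta\,(V-f^*)^\e,\qquad X_f=\e^{-1}\zeta\,(ADV)^\e,\qquad
G_f=\nabla z_f-\e^{-1}\zeta\,(DV)^\e,\qquad H_f=\dv X_f .
\]
Thus $A^\e\nabla z_f=X_f+A^\e G_f$, and $z_f=f^\e-f^*$ on $\bO$. The term of order $\e^{-2}$ in $H_f$
vanishes by \eqref{half}. The gradient $\nabla\zeta$ is supported where $t=\delta/\e\in[t_*/2,t_*]$, and
there $|\nabla\zeta|b\le C\kappa t_*b\le C\kappa\Gamma$. By Lemma \ref{decay}, \eqref{env} and \eqref{slow},
\begin{equation}\label{point}
|z_f|\le Cb,\quad|X_f|\le\frac{C\gamma}\e,\quad|G_f|+\delta|H_f|\le C(1+\kappa\Gamma),\quad
|H_f|\le\frac C\e\Big(\gamma+\frac{\kappa\Gamma}{1+t}\Big).
\end{equation}
All four functions vanish for $t>t_*$, and $dx\approx\e\,dt\,dS$. Since $R\kappa^2t_*=\kappa$,
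\eqref{tau} gives
\begin{equation}\label{res}
\mathsf r_f^2:=\norm{G_f}_{L^2}^2+\norm{\delta H_f}_{L^2}^2
\le C\int_\bO\Big(R+\kappa\frac{\Gamma(t_*)^2}{t_*}\Big)dS\le CJ .
\end{equation}

Split $v_\e(f)=v_f^0+v_f^1$, where $v_f^0$ and $v_f^1$ solve $\cL_\e v=0$ with boundary values $f^*$
and $f^\e-f^*$. Let $\bar f$ be $f^*\circ\pi$ times a fixed cutoff equal to $1$ near $\bO$. Then
$\norm{\nabla v_f^0}_{L^2}\le C$. The function $r_f=z_f-v_f^1$ belongs to $H_0^1(\Omega)$, and
\[
\fa(r_f,r_f)=\fa(z_f,r_f)=\int_\Omega(A^\e G_f\cdot\nabla r_f-H_f\cdot r_f).
\]
By Hardy's inequality, $\norm{\nabla r_f}_{L^2}\le C\mathsf r_f$. In particular
\begin{equation}\label{grad}
\norm{\nabla v_\e(f)-\e^{-1}\zeta(DV)^\e}_{L^2(\Omega)}\le CJ^{1/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{energy}]
Solutions of $\cL_\e v=0$ are $\fa$-orthogonal to $H_0^1$. Hence
\[
\fa(v_\e(f),v_\e(g))=\fa(z_f,z_g)-\fa(r_f,r_g)+\fa(z_f-r_f,\bar g)+\fa(\bar f,z_g-r_g)+\fa(v_f^0,\bar g).
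\]
Integration by parts gives
\[
\fa(z_f,z_g)=-\frac1\e\int_\bO(\cN f)^\e\cdot(g^\e-g^*)
+\int_\Omega\big(G_f\cdot X_g+A^\e G_f\cdot G_g-H_f\cdot z_g\big).
\]
With $\mathsf r=\mathsf r_f+\mathsf r_g$ we conclude that
\begin{equation}\label{split}
\cR_\e(f,g)=I_\e+I_\e'+\fa(v_f^0,\bar g)+O(\mathsf r+\mathsf r^2),
\end{equation}
where
\[
I_\e=\int_\Omega\big(G_f\cdot X_g-H_f\cdot z_g+X_f\cdot\nabla\bar g+X_g\cdot\nabla\bar f\big),\qquad
I_\e'=\frac1\e\int_\bO(\cN f)^\e\cdot g^* .
\]
By \eqref{point}, the integrand of $I_\e$ is at most $C\e^{-1}(\gamma+\kappa b\Gamma/(1+t))$. So
$|I_\e|\le CJ$ by \eqref{env} and \eqref{tau}. Thus $\cR_\e=I_\e'+O(J)$.

For general $\Omega$, the divergence theorem gives
$I_\e'=-\int_\Omega(H_f\cdot\bar g+X_f\cdot\nabla\bar g)$. This is $O(J|\log\e|^2)$ by \eqref{point} and
\eqref{tau}. Lemma \ref{scale} with $N$ large proves the first assertion.

Let $\Omega$ be strictly convex. Expand $\cN f$ in Fourier series and apply Lemma \ref{osc}(a). By the
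last assertion of Lemma \ref{decay}, the zero mode and all the stationary-point terms vanish.
Hence $I_\e'=O(|\log\e|)$ for $d=2$, and $I_\e'\to0$ for $d\ge3$ by dominated convergence in $k$.
In view of \eqref{J}, the case $d=2$ is proved.

For $d\ge3$ it remains to show that the other terms of \eqref{split} converge. The function
$\tau_\infty=\sum|k|^{-d-1}/\varrho_k$ is integrable on $\bO$. Where it is finite, $b\in L^2(0,\infty)$, so
$\Gamma(t)^2/t\to0$. By \eqref{res}, \eqref{tau} and dominated convergence, $\mathsf r\to0$. The term
$\fa(v_f^0,\bar g)$ converges because $A^\e\nabla v_f^0\rightharpoonup\widehat A\nabla v_0(f)$, by the
classical homogenization theorem.

Write $I_\e$ in the coordinates $x+\e tn(x)$, $x\in\bO$. The integrand is dominated by
$C(\gamma+b\Gamma/(1+t))$, which is integrable on $\bO\times(0,\infty)$ by \eqref{tau}. So the part
$t>\ell$ is small for large $\ell$, uniformly in $\e$. For $t\le\ell$ and small $\e$ we have $\zeta=1$, and
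the integrand is $\Phi(x,x/\e+tn,t)+O_\ell(\e)$. Here $\Phi$ is built from $V-f^*$, $ADV$, $f^*$, their
analogues for $g$, and their $x$-derivatives. It is independent of $\e$, bounded, and continuous in
$(y,t)$. By Lemma \ref{equi}, $I_\e$ converges.
\end{proof}

\section{Homogenization of the Boundary Layer}\label{s5}
Call a family $s_\e$ \emph{stable} if it is bounded and, when \eqref{I} holds, convergent. By Lemma
\ref{equi}, $\int_\bO\Phi^\e dS$ is stable for continuous $\Phi$.

\begin{lemma}\label{weak}
Let $F\in C^\infty(\overline\Omega)$, with $u_j$ as in {\rm(P5)}. Then, with $s_\e$ stable,
\[
\Ag{v_\e(f),F}=\int_\bO(\omega^Tf)^\e\cdot\partial_nu_0\,dS+\e\,\cR_\e(u_1,f)+\e s_\e .
\]
\end{lemma}
\begin{proof}
Since $n$ points inward, Green's formula gives
\[
\Ag{v_\e(f),F}=\int_\bO f^\e\cdot(n\cdot A^\e\nabla T_\e F),\qquad
\fa(v_\e(u_j),v_\e(f))=-\int_\bO f^\e\cdot(n\cdot A^\e\nabla v_\e(u_j)).
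\]
Insert \eqref{two} and the definition of $\cR_\e$. With $\Phi_j=n\cdot A(\nabla_xu_{j-1}+\nabla_yu_j)-\cN u_j$,
\[
\Ag{v_\e(f),F}=\sum_{j=1}^2\Big\{\e^{j-1}\int_\bO(f\cdot\Phi_j)^\e+\e^j\cR_\e(u_j,f)\Big\}+O(\e^2).
\]
On $\bO$ we have $\nabla u_0=n\,\partial_nu_0$ and $u_1=\chi_n\partial_nu_0$. So
$\Phi_1=\omega\,\partial_nu_0$. Also $\e\cR_\e(u_2,f)\to0$ by Proposition \ref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
For $F\in L^2(\Omega)$ and $u_0=T_0F$, Green's formula and the definition of $f^*$ give
\begin{equation}\label{v0}
\Ag{v_0(f),F}=\int_\bO[\omega^Tf]\cdot\partial_nu_0\,dS .
\end{equation}
The bound $C_F\alpha_\e$ follows from Lemma \ref{weak}, Proposition \ref{energy} and Lemma \ref{osc}(a).

For the $L^2$ estimate let $\norm F_{L^2}=1$, so that $\norm{u_0}_{H^2}\le C$. Put
$h=\zeta_0(\delta/\e)f(\pi x,x/\e)$. It is supported in $\Omega_\e=\{\delta\le\e\}$, and
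$|h|+\e|\nabla h|\le C$. Since $v_\e(f)-h\in H_0^1$,
\[
\Ag{v_\e(f),F}=\Ag{h,F}-\fa(T_\e F,h)=-\fa(T_\e F,h)+O(\e^{1/2}).
\]
Let $\Xi_j=A^\e(e_jI+\nabla\chi_j-DV_n\chi_j)^\e$. By (P4), (P1) and \eqref{grad}, in $\Omega_\e$,
\[
A^\e\nabla T_\e F=\Xi_j\partial_ju_0+\e W_j\partial_ju_0+\e W_0,\qquad
\norm{W_j}_{L^2(\Omega_\e)}\le CJ^{1/2}\quad(0\le j\le d).
\]
We have $\norm{\nabla u_0}_{L^2(\Omega_\e)}\le C\e^{1/2}$. So the last two terms contribute
$O(\e^{1/2}J^{1/2})$ to $\fa(T_\e F,h)$. By \eqref{point}, $\Xi_j$ and $\dv\Xi_j$ are bounded in
$\Omega_\e$. On $\bO$, $n\cdot\Xi_j\partial_ju_0=\omega^\e\partial_nu_0$. Integrating by parts and
subtracting \eqref{v0}, we find, uniformly in $F$,
\[
\Ag{v_\e(f)-v_0(f),F}=\int_\bO\big(\omega^Tf-[\omega^Tf]\big)^\e\cdot\partial_nu_0\,dS+O(\e^{1/2}J^{1/2}).
\]
If $\Omega$ is strictly convex, then $\e^{1/2}J^{1/2}\le C\beta_\e$ by \eqref{J}. The integral is
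$O(\beta_\e)$ by Lemma \ref{osc}(b), summed over the Fourier modes. Under \eqref{I} alone,
$\e J\to0$ by Lemma \ref{scale}. The oscillating factor tends weakly to zero in $L^2(\bO)$ by Lemma
\ref{equi}, while $\partial_nu_0$ ranges over a precompact subset of $L^2(\bO)$. So the right side
tends to zero uniformly in $F$.
\end{proof}

\section{Expansion of Dirichlet Eigenvalues}\label{s6}
Put $Q=T_\e-T_0$, so that $\norm Q\le C\e$. Write $S_\e$ as the integral of $(z-T_\e)^{-1}$ over a small
circle about $\lambda_0^{-1}$. The resolvent identity gives the standard expansion
\cite[Chapter II]{Ka}
\begin{equation}\label{kato}
S_\e=S_0+\cG QS_0+S_0Q\cG+O(\e^2).
\end{equation}
We identify symmetric operators on $\cE$ with quadratic forms.

\begin{lemma}\label{matrix}
Let $\cM=S_0QS_0+S_0Q\cG QS_0$, acting on $\cE$. Then
\[
\lambda_{\e,L+j}-\lambda_0=\theta_j(-\lambda_0^2\cM+\lambda_0^3\cM^2)+O(\e^3).
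\]
\end{lemma}
\begin{proof}
For $\phi\in\cE$ with $\norm\phi=1$ we have
$\norm{S_\e\phi}^2=1-\norm{(I-S_\e)\phi}^2=1+O(\e^2)$. So $S_\e$ maps $\cE$ onto the range of $S_\e$.
By \eqref{kato},
\[
\Ag{(T_\e-\lambda_0^{-1})S_\e\phi,S_\e\phi}=\Ag{S_\e\phi,Q\phi}=\Ag{\cM\phi,\phi}+O(\e^3).
\]
Since $\cM=O(\e)$, the min-max principle shows that the numbers
$\nu=\lambda_{\e,L+j}^{-1}-\lambda_0^{-1}$ are the eigenvalues of $\cM$ up to $O(\e^3)$. Finally,
$\lambda_{\e,L+j}-\lambda_0=-\lambda_0^2\nu+\lambda_0^3\nu^2+O(\e^3)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\phi\in\cE$ and $f=\chi\nabla\phi$. Applying \eqref{two} with $F=\lambda_0\phi$ gives
\begin{equation}\label{Q}
\lambda_0Q\phi=\e\big(f^\e+T_0\cC\phi-v_\e(f)\big)+\e^2\big(u_2^\e-v_\e(u_2)\big)+O(\e^3).
\end{equation}
Pair this with $F$. Write $\chi$ as the Laplacian of a periodic function and integrate by parts
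twice. Since $\phi=0$ on $\bO$, this gives $\Ag{f^\e,\phi}=O(\e^2)$. The term of order $\e^2$ in
\eqref{Q} has a stable coefficient, by Lemma \ref{weak} and Proposition \ref{energy}. Applying Lemma
\ref{weak} to $v_\e(f)$, with $u_0=\phi$ and $u_1=f$ on $\bO$, we obtain
\begin{equation}\label{key}
-\lambda_0^2\Ag{Q\phi,\phi}=\e q_\e(\phi)+\e^2\cR_\e(f,f)+\e^2s_\e,\qquad s_\e\text{ stable}.
\end{equation}
The other terms of $-\lambda_0^2\cM+\lambda_0^3\cM^2$ are $O(\e^2)$. By polarization on the
finite-dimensional space $\cE$, Lemma \ref{matrix} and Proposition \ref{energy} give \eqref{general}.
Under \eqref{I}, $q_\e\to q_0$ by Lemma \ref{equi}. If $\bO$ has type at most $p$, van der Corput's
estimate \cite[Chapter VIII, \S2.2]{St} bounds $\int_\bO ce^{2\pi i\xi\cdot x}dS$ by
$C|\xi|^{-1/p}\norm c_{\mathrm{Lip}}$. Hence $q_\e=q_0+O(\e^{1/p})$. This proves Theorem \ref{T2}.

Now let $\Omega$ be strictly convex. Lemma \ref{osc}(a), summed over $k$, shows that
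\[
q_\e-q_0-\e^{(d-1)/2}p_{1/\e}
\]
is $O(\e|\log\e|)$ for $d=2$ and $o(\e)$ for $d\ge3$. With \eqref{key} and Proposition \ref{energy},
this settles $d=2$.

For $d\ge3$, $\cR_\e(f,f)$ and $s_\e$ converge, and so does $\e^{-2}\cM^2$. It remains to treat
$\e^{-2}\Ag{\cG Q\phi,Q\phi}$. Put $h_\e=v_\e(f)-v_0(f)$. By \eqref{Q},
\[
\lambda_0Q\phi=\e(f^\e+K^{bl}\phi-h_\e)+O(\e^2).
\]
We have $\norm{f^\e}_{H^{-1}}\le C\e$ and $\cG=\lambda_0(I-S_0)+\lambda_0\cG T_0$. Hence
$\cG f^\e=\lambda_0f^\e+O(\e)$ in $L^2$, and in every smooth domain
\begin{equation}\label{GQ}
\cG Q\phi=\e\big(f^\e+\Psi^{bl}\phi-\lambda_0^{-1}\cG h_\e\big)+O(\e^2)\qquad\text{in }L^2(\Omega).
\end{equation}
By Theorem \ref{T4}, $h_\e\to0$ in $L^2$. Also $f^\e\rightharpoonup0$, and $\norm{f^\e}_{L^2}$ converges. So
$\e^{-2}\Ag{\cG Q\phi,Q\phi}$ converges. Let $q_1$ be the sum of these limits, with the coefficients
given by \eqref{key} and Lemma \ref{matrix}. This proves the expansion for $d\ge3$, and \eqref{main}
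follows. For $d\ge4$, note that $\e^{(d+1)/2}=o(\e^2)$ and that $\theta_j(q_0+\e q_1)$ has a right
derivative at $\e=0$.
\end{proof}

\section{Expansion of Dirichlet Eigenfunctions}\label{s7}
\begin{proof}[Proof of Theorem \ref{T3}]
By \eqref{GQ} and Theorem \ref{T4}, $\cG QS_0-\e\Pi_\e$ is $O(\e\beta_\e)$ in the strictly convex case,
and $o(\e)$ under \eqref{I}. Take adjoints and use \eqref{kato} to get \eqref{proj} and its version
under \eqref{I}. If $\lambda_0$ is simple, then
$\phi_\e=S_\e\phi_0/\norm{S_\e\phi_0}=S_\e\phi_0+O(\e^2)$. Hence
\begin{equation}\label{err}
\phi_\e-\phi_0-\e(\chi^\e\nabla\phi_0+\psi)=-\e\lambda_0^{-1}\cG h_\e+O(\e^2)\qquad\text{in }L^2(\Omega).
\end{equation}
This proves \eqref{efun} and its version under \eqref{I}.

For the interior estimates let $\theta=q_0(\phi_0)$ and $\Omega'\Subset\Omega''\Subset\Omega$, with $\Omega''$
smooth. By definition, $\psi=(I-S_0)K^{bl}\phi_0+\lambda_0T_0\psi$. Therefore
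\[
\cL_0\psi=\cC\phi_0+\theta\phi_0+\lambda_0\psi ,
\]
and $\psi$ is smooth in $\Omega$. This identity is the solvability condition of the cell problem for a
smooth $u_3(x,y)$ such that
\[
U=\phi_0+\e(\chi^\e\nabla\phi_0+\psi)+\e^2(\varUpsilon^\e\nabla^2\phi_0+\chi^\e\nabla\psi)+\e^3u_3^\e
\]
satisfies $\cL_\e U=(\lambda_0+\e\theta)U+O(\e^2)$ in $\Omega''$. By \eqref{main}, $w=\phi_\e-U$ satisfies
\[
\norm{(\cL_\e-\lambda_{\e,L})w}_{L^2(\Omega'')}\le C\e\alpha_\e .
\]
The operator $\cG$ is symmetric and preserves $C^\infty(\overline\Omega)$. So \eqref{err} and Theorem
\ref{T4} give $\Ag{w,F}=O(\e\alpha_\e)$ for each smooth $F$ supported in $\overline{\Omega''}$. By the
uniform boundedness principle, $\norm w_{H^{-N}(\Omega'')}\le C\e\alpha_\e$ for some $N$. Combine
Caccioppoli's inequality with interpolation between $H^1$ and $H^{-N}$, applied to cutoffs of $w$.
For concentric balls $B_r\subset B_s\subset\Omega''$ and some fixed $N'$, this gives
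\[
\norm w_{H^1(B_r)}\le\tfrac12\norm w_{H^1(B_s)}+C(s-r)^{-N'}\e\alpha_\e .
\]
The usual iteration in the radius yields $\norm w_{H^1(\Omega')}\le C\e\alpha_\e$. Expanding $U$ and
$\nabla U$ finishes the proof.
\end{proof}

\section{Optimality}\label{s8}
We prove Theorem \ref{T5}. Here $m=1$, and $\phi=\phi_0>0$ is the first eigenfunction of $\cL_0$. The main
example is
\begin{equation}\label{lam}
A=\operatorname{diag}(a,1/a,\dots,1/a),\qquad1/a=1+\chi_1'(y_1),\qquad\chi_1=\tfrac1{10}\cos2\pi y_1 .
\end{equation}
Its first corrector is the displayed $\chi_1$, the other $\chi_j$ vanish, and $\widehat A=I$. For
$n=\pm e_1$ we have $V_n\chi_1=\chi_1(y_1\mp t)$. So in these directions $\cN_n\chi_1=0$, $\omega=1$ and
$E=\pm\chi_1$. In parts (a) and (b), $\Omega$ is a ball whose projection on the $x_1$-axis is $(0,1)$.

\begin{proof}[Proof of {\rm(a)}]
For $d=2,3$ use \eqref{lam}. Only $k=\pm e_1$ contribute to $p_s$. The boundary point with $x_1=0$
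contributes a constant. The point with $x_1=1$ contributes a multiple of
$\cos(2\pi s-\pi(d-1)/4)$, which is nonzero by Hopf's lemma. The claims follow from Theorem \ref{T1}.

For $d\ge4$ take $A=\operatorname{diag}(1,a,1,\dots,1)$ with $a=1+\frac12\cos2\pi y_1$. Then $\chi=0$ and
$\widehat A=I$. The only nonzero second corrector is $\varUpsilon=\varUpsilon_{22}(y_1)$, with
$-\varUpsilon''=a-1$. So $\cC=0$ and $q_0=0$. Integration by parts and Lemma \ref{osc}(a) give
$\int_\Omega(a^\e-1)(\partial_2\phi)^2=o(\e^2)$. For $\varphi\in C_c^\infty(\Omega)$, the Rayleigh quotient of
$\phi+\e^2\varUpsilon^\e\varphi$ is therefore
\[
\lambda_0+\e^2[(\varUpsilon')^2]\int_\Omega(\varphi^2-2\varphi\,\partial_2^2\phi)+o(\e^2).
\]
Taking $\varphi$ close to $\partial_2^2\phi$ in $L^2$ gives $\lambda_{\e,1}\le\lambda_0-c\e^2$.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Use \eqref{lam}, so that $f=\chi_1(y_1)\partial_1\phi$. Let $x^+$ be the boundary point with $x_1=1$.
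Since $\partial_1\phi(x^+)\ne0$ and $f^*$ is continuous, there are an interval $\mathcal I\subset\T$ and
$c_1>0$ with $|f-f^*|\ge2c_1$ for $x$ near $x^+$ and $y_1\in\mathcal I$.

Take such an $x$ with $\varrho=\varrho_{e_1}\ge\e^{1/2}$, and put $\ell=\e/\varrho\le\e^{1/2}$. On
$\bO\cap B(x,2\ell)$ we have $\ell|\nabla_{\tan}f^\e|+\ell^2|\nabla^2_{\tan}f^\e|\le C$. By (P1),
$|\nabla v_\e(f)|\le C/\ell$ in $\Omega\cap B(x,\ell)$. Also $v_0(f)$ is continuous on $\overline\Omega$. So if
$x_1/\e\in\mathcal I$, then $|h_\e|\ge c_1$ on the normal segment of length $c\ell$ from $x$. With
$s=1-x_1\approx\varrho^2$ we get
\[
\norm{h_\e}_{L^2}^2\ge c\,\e\int_{\{C\e\le s\le c,\ (1-s)/\e\in\mathcal I\}}s^{(d-4)/2}\,ds\ge c\beta_\e^2 .
\]
By Theorem \ref{T4}, $\norm{S_0h_\e}\le C\alpha_\e=o(\beta_\e)$. Hence
$\norm{\cG h_\e}\ge c\norm{(I-S_0)h_\e}\ge c\beta_\e$. Now use \eqref{err}.
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
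Use \eqref{lam} with $d=2$. We first claim that for $n=(1,-\nu)/\sqrt{1+\nu^2}$,
\begin{equation}\label{cone}
\cN_n\chi_1=-2\pi|\nu|\chi_1+o(\nu)\qquad\text{as }\nu\to0,\text{ uniformly in }y .
\end{equation}
In the coordinates $(y_1+\chi_1(y_1),y_2)$, the equation $\cL_1u=0$ is Laplace's equation. Consider the
slice $\{y_1>s+\nu y_2\}$, and dilate the new coordinates by the factor $|\nu|$ about the boundary
point with $y_2=0$. The domain tends locally smoothly to the half-plane $\{X_1>0\}$, and the
boundary values are $\chi_1(s\pm X_2)$. By Schauder estimates and uniqueness of bounded harmonic
functions, the solutions converge in $C^1$ near the origin to $e^{-2\pi X_1}\chi_1(s\pm X_2)$,
uniformly in $s$. The conormal derivative is $|\nu|\partial_{X_1}u+O(\nu^2)$. This proves \eqref{cone}.

Fix a smooth domain whose boundary contains $\{0\}\times[-1,2]$, and which lies on the side $x_1>0$ near
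this segment. For smooth $g$ supported in $[0,1]$ with $\norm g_\infty$ small, let $\Omega_g$ be obtained
by replacing the segment with the graph $x_1=g(x_2)$. In $\Omega_g$ put
\[
\Theta_\e(g)=\e^{-2}\big(\lambda_{\e,1}-\lambda_{0,1}-\e q_\e(\phi)\big).
\]
For fixed $\e$ this is continuous in $g$ for the $C^\infty$ topology. By Baire's theorem it suffices to
show that, for each $\ell$, the open set
\[
\mathcal U_\ell=\{g:\ |\Theta_\e(g)|>\ell\text{ for some }\e<1/\ell\}
\]
is dense. Functions vanishing on some interval $[0,3r]$ are dense. Fix such a $g$, and let
$\Omega=\Omega_g$ and $f=\chi_1\partial_1\phi$.

Choose $0\le\varphi\in C_c^\infty(r,2r)$, $\varphi\ne0$, and put $g_1=N^{-1/2}\varphi\sin^2(Nx_2)$. For large
$N$,
\[
\norm{g_1}_\infty\le CN^{-1/2},\qquad\norm{g_1}_{H^{1/2}}\le C,\qquad\norm{g_1'}_{L^1}\ge cN^{1/2}.
\]
Let $\Omega'=\Omega_{g+\e g_1}\subset\Omega$, and let $\e\to0$ with $N$ fixed. Then $\Omega'\to\Omega$ in
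$C^\infty$. All our constants depend on the domain only through finitely many derivatives of its
boundary charts and the spectral gap. So they are independent of $N$ once $\e<\e(N)$. The first
eigenfunction of $\cL_0$ in $\Omega'$ differs from $\phi$ by $O_N(\e)$ in each $C^k(\overline{\Omega'})$. By
Proposition \ref{energy} and bilinearity, replacing it with $\phi$ changes $\cR_\e$ by $o(1)$. Thus
\eqref{key} and Lemma \ref{matrix} give
\[
\Theta_\e(g+\e g_1)-\Theta_\e(g)\le\cR_\e^{\Omega'}(f,f)-\cR_\e^{\Omega}(f,f)+C .
\]

We compare the two parts of $\cR_\e$. Let $v=v_\e(f)$ in $\Omega$. Its boundary values do not oscillate on
the flat piece, so (P1) gives $|\nabla v|\le C$ in a fixed neighbourhood of $\{0\}\times[r,2r]$. On
$\partial\Omega'$, the function $f^\e-v$ is supported over $[r,2r]$. It equals
$(\chi_1(g_1)-\chi_1(0))\partial_1\phi(0,x_2)$ plus a term of size $O(\e)$ and Lipschitz norm $O(1)$. So it
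has an extension $h$, supported in that neighbourhood, with $\norm h_{H^1(\Omega')}\le C$. Using $v+h$ as a
competitor in $\Omega'$ shows that the energy increases by at most $C$.

On the flat piece of $\bO$, $\cN f=0$. By \eqref{cone} with $\nu=\e g_1'$, the boundary integral in $\cR_\e$
changes by
\[
-2\pi\int|g_1'|\,\chi_1(g_1)^2\,(\partial_1\phi(0,x_2))^2\,dx_2+o(1)\le-cN^{1/2},
\]
where we used Hopf's lemma and $\chi_1(0)\ne0$. Hence
$\Theta_\e(g+\e g_1)-\Theta_\e(g)\le C-cN^{1/2}$. For large $N$ and all small $\e$ this is less than $-2\ell$.
So $g$ or $g+\e g_1$ lies in $\mathcal U_\ell$, and $\mathcal U_\ell$ is dense.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASS} H. Aleksanyan, H. Shahgholian, P. Sj\"olin, \emph{Applications of Fourier analysis in
homogenization of the Dirichlet problem: $L^p$ estimates}, Arch. Ration. Mech. Anal. 215 (2015).
\bibitem{AKMP} S. Armstrong, T. Kuusi, J.-C. Mourrat, C. Prange, \emph{Quantitative analysis of boundary
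layers in periodic homogenization}, Arch. Ration. Mech. Anal. 226 (2017), 695--741.
\bibitem{AL} M. Avellaneda, F.-H. Lin, \emph{Compactness methods in the theory of homogenization},
Comm. Pure Appl. Math. 40 (1987), 803--847.
\bibitem{BLP} A. Bensoussan, J.-L. Lions, G. Papanicolaou, \emph{Asymptotic Analysis for Periodic
Structures}, North-Holland, 1978.
\bibitem{Fe} C. Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. 9 (1983), 129--206.
\bibitem{FZ} W. Feldman, Y. P. Zhang, \emph{Continuity properties for divergence form boundary data
homogenization problems}, Anal. PDE 12 (2019); arXiv:1801.10604.
\bibitem{GM11} D. G\'erard-Varet, N. Masmoudi, \emph{Homogenization in polygonal domains},
J. Eur. Math. Soc. 13 (2011), 1477--1503.
\bibitem{GM12} D. G\'erard-Varet, N. Masmoudi, \emph{Homogenization and boundary layers},
Acta Math. 209 (2012), 133--178.
\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1995.
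\bibitem{KLS} C. Kenig, F. Lin, Z. Shen, \emph{Estimates of eigenvalues and eigenfunctions in periodic
homogenization}, J. Eur. Math. Soc. 15 (2013), 1901--1925.
\bibitem{Mo} S. Moskow, \emph{A cell problem for the boundary density and approximation of boundary
correctors in homogenization theory}, arXiv:2610.17026.
\bibitem{MV} S. Moskow, M. Vogelius, \emph{First-order corrections to the homogenised eigenvalues of a
periodic composite medium. A convergence proof}, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997), 1263--1299.
\bibitem{Os} J. Osborn, \emph{Spectral approximation for compact operators}, Math. Comp. 29 (1975), 712--725.
\bibitem{Pr1} C. Prange, \emph{First-order expansion for the Dirichlet eigenvalues of an elliptic system
with oscillating coefficients}, Asymptot. Anal. 83 (2013), 207--235.
\bibitem{Pr2} C. Prange, \emph{Asymptotic analysis of boundary layer correctors in periodic
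homogenization}, SIAM J. Math. Anal. 45 (2013); arXiv:1205.1472.
\bibitem{SV} F. Santosa, M. Vogelius, \emph{First-order corrections to the homogenized eigenvalues of a
periodic composite medium}, SIAM J. Appl. Math. 53 (1993), 1636--1668.
\bibitem{SZ18} Z. Shen, J. Zhuge, \emph{Boundary layers in periodic homogenization of Neumann problems},
Comm. Pure Appl. Math. 71 (2018); arXiv:1610.05273.
\bibitem{SZ20} Z. Shen, J. Zhuge, \emph{Regularity of homogenized boundary data in periodic homogenization
of elliptic systems}, J. Eur. Math. Soc. 22 (2020); arXiv:1707.03160.
\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{Zh18} J. Zhuge, \emph{Homogenization and boundary layers in domains of finite type},
Comm. Partial Differential Equations 43 (2018); arXiv:1612.05383.
\bibitem{Zh} J. Zhuge, \emph{First-order expansions for eigenvalues and eigenfunctions in periodic
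homogenization}, arXiv:1804.10739.
\end{thebibliography}
\end{document}
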